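\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cstu}{\mathrm C^*_u}
\newcommand{\cstr}{\mathrm C^*_r}
\newcommand{\roeq}{\mathrm Q^*_u}
\newcommand{\cstar}{$\mathrm C^*$}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Fin}{Fin}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{claim}[theorem]{Claim}
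\numberwithin{equation}{section}

\begin{document}

\title{Rigidity of uniform Roe algebras and their quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every isomorphism between uniform Roe algebras of arbitrary uniformly locally finite coarse spaces is, up to an inner automorphism, induced by a bijective coarse equivalence, and that Morita equivalence of these algebras implies coarse equivalence. The method applies to quotients. For metric spaces, we prove in ZFC that every isomorphism of uniform Roe coronas preserves the canonical masa up to unitary conjugacy. For discrete groups, any one nonzero quotient of the uniform Roe algebra determines the group up to coarse equivalence. We also show that principal \'etale groupoids over Stonean spaces are determined up to equivalence by their reduced \cstar-algebras. Neither property~A nor any condition on ghosts is assumed.
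\end{abstract}
\maketitle

\section{Introduction}

The uniform Roe algebra $\cstu(X)$ of a uniformly locally finite (u.l.f.) coarse space $X$ contains $\ell_\infty(X)$ as a maximal abelian subalgebra (masa), and this pair determines $X$ up to bijective coarse equivalence. Rigidity theorems recover $X$ from the algebra alone. The first ones concerned metric spaces with property~A (\cite{SW,WW,BFVc}). Braga, Farah and Vignati then removed metrizability: by \cite[Theorem~1.3]{BFV}, u.l.f.\ coarse spaces with isomorphic uniform Roe algebras are bijectively coarsely equivalent if one of them has property~A.

Property~A has since been removed as well. For metric spaces, coarse equivalence was obtained in \cite{BBFKVW}, even from Morita equivalence; see \cite{MV} for countably generated coarse structures. Vignati obtained a bijection in the metric case and showed that the masa is preserved up to unitary conjugacy (\cite{Vig}, see also \cite{Kru}). Most recently, Zhang proved that arbitrary u.l.f.\ coarse spaces with isomorphic uniform Roe algebras are bijectively coarsely equivalent (\cite{Zha}).

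These proofs begin by using compact operators to implement the isomorphism by a unitary. That step is unavailable for quotients such as the \emph{uniform Roe corona} $\roeq(X)=\cstu(X)/\cK(\ell_2(X))$ of a metric space. The rigidity theorems for coronas in \cite{BFVc,BBFKVW} use forcing axioms to lift the isomorphism, and under the Continuum Hypothesis $\roeq(X)$ need not determine $X$ (\cite[Theorem~B]{BrF}). We study the following two problems. The \emph{canonical masa} of a quotient of $\cstu(X)$ is the image of $\ell_\infty(X)$.

\begin{problem}[Masa rigidity]
Does an isomorphism between quotients of uniform Roe algebras preserve the canonical masa up to unitary conjugacy?
\end{problem}

\begin{problem}[Morita rigidity]
Are arbitrary u.l.f.\ coarse spaces with Morita equivalent uniform Roe algebras coarsely equivalent?
\end{problem}

Ideals are closed and two-sided. An ideal of $\cstu(X)$ is \emph{geometric} if it is generated by its intersection with $\ell_\infty(X)$. The zero ideal is geometric, and so is $\cK(\ell_2(X))$ when $X$ is metric. For an injective partial map $f$, we write $v_f$ for the partial isometry $\delta_x\mapsto\delta_{f(x)}$.

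\begin{theorem}\label{T.main}
Let $X$ and $Y$ be u.l.f.\ coarse spaces, let $I\subseteq\cstu(X)$ and $J\subseteq\cstu(Y)$ be ideals at least one of which is geometric, and let
\[
\Phi\colon\cstu(X)/I\to\cstu(Y)/J
\]
be an isomorphism. Suppose that one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $I=0$ and $J=0$.
\item One of the two coarse structures is countably generated.
\end{enumerate}
Then there is a unitary $u\in\cstu(Y)/J$ such that $\Ad u\circ\Phi$ maps the canonical masa onto the canonical masa.

In case \textup{(a)}, $\Phi=\Ad(wv_f)$ for a unitary $w\in\cstu(Y)$ and a bijective coarse equivalence $f\colon X\to Y$. In particular, $\mathrm{Out}(\cstu(X))$ is the group of bijective coarse equivalences of $X$ modulo closeness.
\end{theorem}

Case (a) contains \cite[Theorem~1.3]{BFV} and the theorem of \cite{Zha}, and it extends \cite[Theorem~C]{Vig} to all u.l.f.\ coarse spaces. Case (b) is our main contribution to Theorem~\ref{T.main}. It fails if neither ideal is required to be geometric (Proposition~\ref{P.ghost}). We do not settle the case in which the ideals are nonzero and neither coarse structure is countably generated.

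The second problem has a positive answer.

\begin{theorem}\label{T.Morita}
For u.l.f.\ coarse spaces $X$ and $Y$, the following are equivalent.
\begin{enumerate}
\item $X$ and $Y$ are coarsely equivalent.
\item $\cstu(X)$ and $\cstu(Y)$ are Morita equivalent.
\item $\cstu(X)$ and $\cstu(Y)$ are stably isomorphic.
\end{enumerate}
\end{theorem}

For (1)$\Rightarrow$(2)$\Leftrightarrow$(3), see \cite{BNW,BGR}. For general coarse spaces, (2)$\Rightarrow$(1) was proved in \cite{BFV} assuming that all ghost projections in matrix algebras over $\cstu(X)$ and $\cstu(Y)$ are compact.

Theorem~\ref{T.main} confines the set theory in corona rigidity to the Boolean algebra $\cP(\N)/\Fin$. An automorphism of this algebra is \emph{trivial} if it is induced by a bijection between cofinite sets. The \emph{boundary groupoid} of $X$ is the restriction of the coarse groupoid of \cite{STY} to $\beta X\setminus X$.

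\begin{theorem}\label{T.corona}
Let $X$ and $Y$ be infinite u.l.f.\ metric spaces.
\begin{enumerate}
\item If $\roeq(X)\cong\roeq(Y)$, then the boundary groupoids of $X$ and $Y$ are isomorphic.
\item If all automorphisms of $\cP(\N)/\Fin$ are trivial, then $\roeq(X)\cong\roeq(Y)$ if and only if $X$ and $Y$ have bijectively coarsely equivalent cofinite subsets.
\end{enumerate}
\end{theorem}

The hypothesis in (2) is consistent (\cite{She}) and follows from the axioms $\mathrm{OCA}+\mathrm{MA}_{\aleph_1}$ (\cite{Vel}). Under those axioms, \cite[Theorem~1.5]{BBFKVW} gives a coarse equivalence. For groups, no extra axiom is needed and the quotient can be arbitrary. As in \cite{BFV}, a discrete group $\Gamma$ carries the coarse structure generated by the graphs of its left translations.

\begin{theorem}\label{T.group}
Let $\Gamma$ and $\Lambda$ be discrete groups, and let $A$ and $B$ be nonzero quotients of $\cstu(\Gamma)$ and $\cstu(\Lambda)$.
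\begin{enumerate}
\item If $A$ and $B$ are Morita equivalent, then $\Gamma$ and $\Lambda$ are coarsely equivalent.
\item If $A\cong B$ and $\Gamma$ is countable, then $\Gamma$ and $\Lambda$ are bijectively coarsely equivalent.
\end{enumerate}
In particular, in ZFC, countably infinite groups have isomorphic uniform Roe coronas if and only if they are bijectively coarsely equivalent.
\end{theorem}

Most of the argument takes place in a class of algebras much larger than that of uniform Roe algebras. The topological terms below are recalled in \S\ref{S.F}.

\begin{theorem}\label{T.groupoid}
Let $G$ and $G'$ be principal Hausdorff \'etale groupoids with compact zero-dimensional unit spaces. Suppose that both unit spaces are Stonean, or that both are F-spaces and $G$ is $\sigma$-compact. If $\cstr(G)$ and $\cstr(G')$ are Morita equivalent, then $G$ and $G'$ are equivalent groupoids.
\end{theorem}

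This covers all free actions of discrete groups on Stonean spaces, for instance the action of a \cstar-simple group on its Furstenberg boundary (\cite{BKKO}).

In \S\ref{S.prelim} we fix notation and isolate the properties of canonical masas that we need. In \S\ref{S.approx} we prove a uniform approximation lemma which requires no strong continuity (Lemma~\ref{L.uniform}); this is what makes quotients accessible. In \S\ref{S.compare} it is used to compare two masas locally. Theorems~\ref{T.main}, \ref{T.Morita} and~\ref{T.groupoid} are proved in \S\ref{S.rigidity}. Coronas, groups and the counterexample are treated in \S\ref{S.appl}.

\section{Preliminaries}\label{S.prelim}

\subsection{Coarse spaces and uniform Roe algebras}\label{S.roe}
Our coarse terminology is that of \cite[\S2]{BFV}, and coarse spaces need not be connected. A bounded operator on $\ell_2(X)$ is \emph{controlled} if the support of its matrix is an entourage, and $\cstu(X)$ is the norm closure of the controlled operators. A \emph{partial translation} is a bijection $g$ between subsets of $X$ whose graph is an entourage. In a u.l.f.\ space every entourage is a finite union of such graphs (\cite[Lemma~2.1]{BFV}). Hence the controlled operators are spanned by the operators $v_gd$ with $d\in\ell_\infty(X)$.

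If $J$ is a geometric ideal, then the projections $\chi_N\in J$, for $N\subseteq X$, form an approximate unit for $J$. Indeed, $J$ is the closed span of the operators $a\chi_Nv_gd$, with $a\in\cstu(X)$ and $\chi_N\in J$. Each of these is fixed by right multiplication by $v_g^*\chi_Nv_g\in J$.

We use the paving theorem of Marcus, Spielman and Srivastava once, in case (a) of Theorem~\ref{T.main}. It is proved in \cite{MSS} for self-adjoint matrices, with a number of pieces depending only on the relative error. The following form is obtained by taking real and imaginary parts and using compactness.

\begin{theorem}\label{T.paving}
Let $X$ be a set, let $T$ be a bounded operator on $\ell_2(X)$ with diagonal $d\in\ell_\infty(X)$, and let $\eps>0$. There is a finite partition $X=\bigsqcup_iS_i$ with $\|\sum_i\chi_{S_i}T\chi_{S_i}-d\|\le\eps$. \qed
\end{theorem}

\subsection{Topological assumptions}\label{S.F}
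Let $\Omega$ be a compact Hausdorff zero-dimensional space. We identify its clopen subsets with the projections of $C(\Omega)$. It is \emph{Stonean} if the closure of every open set is open. Disjoint open sets then have disjoint closures. It is an \emph{F-space} if, whenever $(p_n)$ and $(q_n)$ are sequences of clopen sets with $p_mq_n=0$ for all $m,n$, some clopen set contains every $p_n$ and misses every $q_n$.

Stonean spaces, such as $\beta X$, are F-spaces. A closed subspace of an F-space is an F-space. To see this, extend $p_n$ and $q_n$ to clopen sets $\tilde p_n$ and $\tilde q_n$ of the larger space, and separate the sets $\tilde p_n\setminus\bigcup_{m\le n}\tilde q_m$ from the sets $\tilde q_n\setminus\bigcup_{m\le n}\tilde p_m$.

\subsection{Diagonals}\label{S.diag}
Let $A$ be a unital \cstar-algebra and let $D=C(\Omega)$ be a unital subalgebra, with $\Omega$ zero-dimensional. A \emph{normalizer} is a partial isometry $v\in A$ with $vDv^*\cup v^*Dv\subseteq D$. It induces a homeomorphism $\alpha_v\colon v^*v\to vv^*$, determined by $(v^*dv)(\omega)=d(\alpha_v(\omega))$. Normalizers are closed under products and adjoints, and $Dv\subseteq vD$. Limits over $p\ni\omega$ are taken as $p$ decreases through the clopen neighbourhoods of $\omega$.

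\begin{definition}
We call $D$ a \emph{diagonal} of $A$ if
\begin{enumerate}[label=(D\arabic*)]
\item the normalizers span a dense subspace of $A$, and
\item for all $a\in A$ and $\omega\in\Omega$ there is a scalar $\varphi_\omega(a)$ such that $\lim_{p\ni\omega}\|pap-\varphi_\omega(a)p\|=0$.
\end{enumerate}
\end{definition}

This is a variant of Kumjian's notion (\cite{Kum}) in which no faithful conditional expectation is required. Condition (D2) is excision in the sense of \cite{AAP}. It suffices to check it on a set with dense span, and it implies that $\omega\mapsto\varphi_\omega(a)$ is continuous. Both conditions pass to quotients of $A$.

\begin{lemma}\label{L.free}
A diagonal $D$ is maximal abelian. If normalizers $v$ and $w$ satisfy $\alpha_v(\omega)=\alpha_w(\omega)$, then there is $p\ni\omega$ such that $\alpha_v=\alpha_w$ on $p$ and $vp\in wD$.
\end{lemma}

\begin{proof}
If $a$ commutes with $D$, then $a=\sum_ip_iap_i$ for every finite clopen partition $(p_i)$. So $a\in D$ by (D2) and compactness.

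Let $n=w^*v$. For every $p\ni\omega$, $pnp$ is a nonzero partial isometry, so $|\varphi_\omega(n)|=1$. Choose $p\ni\omega$ with $\|pnp-\varphi_\omega(n)p\|<1$. Then $p'np'\neq0$ for every nonempty clopen $p'\le p$. Therefore $\alpha_n$ is defined and equal to the identity on $p$. Thus $np$ commutes with $D$, and $vp=w(np)\in wD$.
\end{proof}

Let $\ps D$ be the set of all maps $\alpha_v$. It is closed under composition, inversion and restriction to clopen sets. A homeomorphism between clopen sets which locally belongs to $\ps D$ belongs to $\ps D$, since normalizers with orthogonal sources and orthogonal ranges can be added. Let $G(D)$ be the groupoid of germs of $\ps D$. Let $\cE_D$ be the u.l.f.\ coarse structure on the set $\Omega$ whose entourages are the subsets of finite unions of graphs of elements of $\ps D$.

Suppose now that $A=1_DL1_D$, where $1_D$ is a projection in a unital \cstar-algebra $L$. Represent $L$ on the direct sum $H$ of its irreducible representations, one from each equivalence class. By (D2), $a\mapsto\varphi_\omega(1_Da1_D)$ is the only state of $L$ extending evaluation at $\omega$, so it is pure. Every unit vector in $\bigcap_{p\ni\omega}pH$ implements this state. It follows that this subspace lies in one summand of $H$ and is one-dimensional. Fix a unit vector $\delta_\omega$ in it. Then
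\begin{equation}\label{E.strong}
\text{the projections $p\ni\omega$ decrease strongly to the projection onto $\mathbb C\delta_\omega$.}
\end{equation}
The vectors $\delta_\omega$ are orthonormal. A normalizer $v$ sends $\delta_\omega$ to a unimodular multiple of $\delta_{\alpha_v(\omega)}$ if $\omega\in v^*v$, and to $0$ otherwise. Hence their closed span $\ell_2(\Omega)$ is $A$-invariant, and $A$ acts on it by elements of $\cstu(\Omega,\cE_D)$.

\begin{lemma}\label{L.detect}
Let $\mathcal V$ be a set of normalizers such that $\mathcal VD$ has dense span in $A$. Let $h$ be a homeomorphism between clopen subsets of $\Omega$, and suppose that $\inf_{\omega\in\dom h}|\ip{a\delta_\omega}{\delta_{h(\omega)}}|>0$ for some $a\in A$. Then near each point of its domain, $h$ agrees with $\alpha_v$ for some $v\in\mathcal V$. In particular, $h\in\ps D$.
\end{lemma}

\begin{proof}
Approximate $a$ by a finite sum $\sum_iv_id_i$, with $v_i\in\mathcal V$ and with error smaller than the infimum. The closed sets $F_i=\{\omega\mid\alpha_{v_i}(\omega)=h(\omega)\}$ then cover $\dom h$. A neighbourhood of a given $\omega$ is covered by those $F_i$ which contain $\omega$. The corresponding maps $\alpha_{v_i}$ agree near $\omega$ by Lemma~\ref{L.free}.
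\end{proof}

\subsection{Examples}\label{S.examples}
(1) \emph{The canonical masa $D$ of a quotient of $\cstu(X)$ is a diagonal.} A graph of degree at most two is $3$-colourable. So every partial translation splits into finitely many, each of which is an identity map or has disjoint domain and range. For these, (D2) is clear at every point of $\beta X$. Now pass to the quotient.

The spectrum $\Omega$ of $D$ is closed in $\beta X$, hence an F-space. By Lemma~\ref{L.detect}, each element of $\ps D$ is piecewise induced by finitely many partial translations. After removing overlaps between their domains and between their ranges, it is induced by a single one. Thus $G(D)$ is the restriction of the coarse groupoid to $\Omega$. If the coarse structure is countably generated, then the quotient is generated by $D$ and a countable set.

(2) \emph{If $G$ is a principal Hausdorff \'etale groupoid with compact zero-dimensional unit space, then $D=C(G^{(0)})$ is a diagonal of $\cstr(G)$.} The indicator functions of compact open bisections are normalizers with dense span. Each such bisection splits into a clopen subset of $G^{(0)}$ and a compact open bisection without fixed points, which gives (D2). Lemma~\ref{L.detect} gives $G(D)\cong G$. If $G$ is $\sigma$-compact, then $\cstr(G)$ is generated by $D$ and a countable set.

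\section{Uniform approximability and large coefficients}\label{S.approx}

A \emph{filtration} of a unital \cstar-algebra $A$ is an increasing sequence of nonempty subsets $A_n$, closed under scalar multiplication and with dense union, such that for each $m$ some $A_n$ contains $A_m+A_m$ and $A_mA_m$. For bounded $S\subseteq A$, put
\[
r(S)=\lim_n\sup_{a\in S}\dist(a,A_n).
\]
Then $r$ vanishes on finite sets, and for $a,a'\in A$ we have
\begin{gather*}
r(S\cup T)=\max\{r(S),r(T)\},\qquad r(S+T)\le r(S)+r(T),\\
r(aSa')\le\|a\|\|a'\|r(S).
\end{gather*}
For the last inequality, approximate $a$ and $a'$ by elements of $\bigcup_nA_n$. Also, $r(S)\le r(T)+\eps$ if every element of $S$ is within $\eps$ of $T$.

The next lemma takes the place of the Baire category argument of Braga and Farah (\cite[Lemma~4.9]{BF}). Its diagonalization is in the spirit of the results on countable chains in Boolean algebras in \cite{Kop,Cor}.

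\begin{lemma}\label{L.uniform}
Let $(A_n)$ be a filtration of $A$, and let $C=C(\Sigma)$ be a \cstar-subalgebra of $A$, possibly with a different unit. If $\Sigma$ is a compact zero-dimensional F-space, then $r$ vanishes on the unit ball of $C$.
\end{lemma}

\begin{proof}
For a projection $q\in C$, let $\rho(q)$ be the value of $r$ on the set of projections of $C$ below $q$. If $q_1q_2=0$, then
\begin{equation}\label{E.max}
\rho(q_1+q_2)=\max\{\rho(q_1),\rho(q_2)\}.
\end{equation}
Indeed, let $t$ exceed the maximum. There is $n$ such that for every projection $e\le q_1+q_2$ in $C$ we can find $a_i\in A_n$ with $\|eq_i-a_i\|<t$. By orthogonality, $\|e-q_1a_1q_1-q_2a_2q_2\|<t$. These approximants form a bounded set on which $r$ vanishes, so $\rho(q_1+q_2)\le t$.

Suppose that $t=\rho(1_C)$ is positive. Note that $t\le1$. By \eqref{E.max}, the projections $q$ with $\rho(q)<t$ form a proper Boolean ideal. So there is $s\in\Sigma$ with $\rho(q)=t$ for all $q\ni s$. For such $q$, the set $S$ of projections below $q$ which omit $s$ has $r(S)=t$, because the other projections below $q$ form the set $q-S$. We can therefore recursively choose orthogonal projections $e_n\in C$ which omit $s$ and satisfy $\dist(e_n,A_n)>t/2$.

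Partition $\N$ into infinite sets $N_j$, for $j\in\N$. For each $j$, separate the $e_n$ with $n\in N_j$ from the remaining $e_n$ by a clopen set, and then make these sets disjoint. This gives orthogonal projections $q_j\in C$ with $e_n\le q_j$ for $n\in N_j$. Thus $\rho(q_j)\ge t/2$. On the other hand, $r$ vanishes on
\[
T_j=\{aq_j\mid a\in A_j,\ \|a\|\le2\}.
\]
So some projection $e_j'\le q_j$ in $C$ has $\dist(e_j',T_j)>t/3$. Separating the $e'_j$ from the $q_j-e'_j$, we obtain a projection $e\in C$ with $eq_j=e_j'$ for all $j$. Pick $j$ and $a\in A_j$ with $\|e-a\|<t/3$. Then $aq_j\in T_j$ and $\|e'_j-aq_j\|<t/3$, a contradiction.

Hence $\rho(1_C)=0$. Every positive contraction in $C$ is within $2/m$ of an average of $m$ projections of $C$, so $r$ vanishes on the positive contractions. It therefore vanishes on the unit ball.
\end{proof}

We work in the following setting until the end of \S\ref{S.compare}.

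\begin{assumption}\label{A}
Let $L$ be a unital \cstar-algebra with full projections $1_D$ and $1_C$. Let $D=C(\Omega)$ be a diagonal of $A=1_DL1_D$ and let $C=C(\Sigma)$ be a diagonal of $B=1_CL1_C$. Suppose that $\Omega$ and $\Sigma$ are F-spaces. Let $(\delta_\omega)_{\omega\in\Omega}$ and $(\zeta_s)_{s\in\Sigma}$ be the associated orthonormal families in $H$. Put $M=1_CL1_D$, and for $b\in M$ put
\[
k_b(\omega,s)=|\ip{b\delta_\omega}{\zeta_s}|^2.
\]
\end{assumption}

Morita equivalent unital algebras are full corners of their linking algebra (\cite[Theorem~1.1]{BGR}). For isomorphic algebras we take $L=A=B$. The assumption is symmetric in $D$ and $C$, with $b$ replaced by $b^*$.

The letter $p$ denotes projections of $D$, while $q$ and $e$ denote projections of $C$. A set in an argument of a kernel indicates summation, so that $k_b(\omega,S)=\sum_{s\in S}k_b(\omega,s)$. Since $1_D$ is full, we can fix $c_1,\dots,c_m\in L1_D$ with $\sum_ic_ic_i^*=1$.

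\begin{lemma}\label{L.corner}
In the setting of Assumption~\ref{A}, let $(A_n)$ be a filtration of $A$, let $b\in M$ and let $\eps>0$. There is $n$ such that $\dist(c_i^*zb,A_n)<\eps$ for all $i$ and all contractions $z\in C$.
\end{lemma}

\begin{proof}
The map $a\mapsto(c_i^*ac_j)_{i,j}$ embeds $L$ into $M_m(A)$, which is filtered by the matrices with entries in $A_n$. Apply Lemma~\ref{L.uniform} to the image of $C$, and use $c_i^*zb=\sum_j(c_i^*zc_j)(c_j^*b)$.
\end{proof}

The fourth moment estimate in the next proof is adapted from Zhang's \cite[Lemma~4.2]{Zha}, which treats unitaries from $\ell_2(X)$ to $\ell_2(Y)$.

\begin{proposition}\label{P.tight}
In the setting of Assumption~\ref{A}, let $b\in M$ be a contraction and let $\eps>0$. There is $\eta>0$ such that for every $\omega\in\Omega$,
\[
k_b\big(\omega,\{s\mid k_b(\omega,s)\ge\eta\}\big)\ge\|b\delta_\omega\|^2-\eps.
\]
\end{proposition}

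\begin{proof}
Let $A_n$ be the set of sums of $n$ elements $vd$, with $v$ a normalizer of $D$ and $d\in D$. This is a filtration, and for $a\in A_n$ each $a\delta_\omega$ has at most $n$ nonzero coordinates in $\ell_2(\Omega)$. Let $n$ be given by Lemma~\ref{L.corner} for the error $(\eps/2m)^{1/2}$, and put $\eta=\eps^2/(12mn)$.

For $\xi\in H$, define $\hat\xi(i,\omega')=\ip{\xi}{c_i\delta_{\omega'}}$ on $\{1,\dots,m\}\times\Omega$. Fix $\omega$, and let $\xi=zb\delta_\omega$ for a contraction $z\in C$. Then $c_i^*\xi\in\ell_2(\Omega)$, so $\|\hat\xi\|_2^2=\sum_i\|c_i^*\xi\|^2=\|\xi\|^2$. Outside some set of size at most $mn$, the sum of $|\hat\xi|^2$ is at most $\eps/2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E.l4}
\|\xi\|^2\le\eps/2+(mn)^{1/2}\|\hat\xi\|_4^2.
\end{equation}

The set $S=\{s\mid k_b(\omega,s)\ge\eta\}$ is finite. Let $q$ be a clopen set disjoint from $S$. By \eqref{E.strong} and compactness, there is a finite clopen partition $q=\sum_je_j$ such that the vectors $\xi_j=e_jb\delta_\omega$ satisfy $\|\xi_j\|^2<\eta$. The function $V=\sum_j|\hat\xi_j|^2$ has sum at most $1$, and
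\[
V(i,\omega')\le\sum_j\|\xi_j\|^2\|e_jc_i\delta_{\omega'}\|^2\le\eta.
\]
Let $z=\sum_j\sigma_je_j$, where the $\sigma_j$ are independent uniform signs. For complex scalars $\lambda_j$ we have $\mathbb E|\sum_j\sigma_j\lambda_j|^4\le3(\sum_j|\lambda_j|^2)^2$. So $\xi=zb\delta_\omega$ satisfies $\mathbb E\|\hat\xi\|_4^4\le3\sum V^2\le3\eta$. Since $\|\xi\|=\|qb\delta_\omega\|$ for every choice of signs, \eqref{E.l4} gives
\[
\|qb\delta_\omega\|^2\le\eps/2+(3mn\eta)^{1/2}=\eps.
\]
As $q$ increases, $1_C-q$ decreases strongly to the projection onto the span of $\{\zeta_s\mid s\in S\}$. The conclusion follows.
\end{proof}

In particular, $b\delta_\omega\in\ell_2(\Sigma)$. Hence for clopen $q$,
\begin{equation}\label{E.cont}
k_b(\omega,q)=\|qb\delta_\omega\|^2=\varphi_\omega(b^*qb)\quad\text{is continuous in $\omega$.}
\end{equation}
Call $\omega$ and $s$ \emph{related} if $k_b(\omega,s)>0$ for some $b\in M$. Since $1_C$ is full, $M\delta_\omega\ne0$. So every $\omega$ is related to some $s$. By symmetry, every $s$ is related to some $\omega$.

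\section{Comparing two diagonals}\label{S.compare}

An \emph{atlas} is a finite family of homeomorphisms $f_i$, from clopen subsets covering $\Omega$ onto clopen subsets covering $\Sigma$, such that for all $i$ and $j$,
\[
f_j\ps Df_i^{-1}\subseteq\ps C\quad\text{and}\quad f_j^{-1}\ps Cf_i\subseteq\ps D.
\]

\begin{lemma}\label{L.atlas}
If $(f_i)$ is an atlas, then $G(D)$ and $G(C)$ are equivalent. Moreover, every map $F\colon\Omega\to\Sigma$ whose graph is contained in the union of the graphs of the $f_i$ is a coarse equivalence $(\Omega,\cE_D)\to(\Sigma,\cE_C)$.
\end{lemma}

\begin{proof}
Pull back $G(D)$ and $G(C)$ along the surjective local homeomorphisms $\bigsqcup_i\dom f_i\to\Omega$ and $\bigsqcup_i\ran f_i\to\Sigma$. The maps $g\mapsto f_jgf_i^{-1}$ induce an isomorphism between the pullbacks, so the groupoids are equivalent.

Choose $F'\colon\Sigma\to\Omega$ with graph contained in the union of the graphs of the $f_i^{-1}$. The inclusions defining an atlas show that $F$ and $F'$ are coarse. Applied to the identity maps, they show that $F'F$ and $FF'$ are close to the identities.
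\end{proof}

A \emph{link} is a partial isometry $u\in M$ with $uDu^*\subseteq C$ and $u^*Cu\subseteq D$. It induces a homeomorphism $f_u\colon u^*u\to uu^*$. If $u$ and $u'$ are links and $v$ is a normalizer of $D$, then $u'vu^*$ is a normalizer of $C$. So a finite family of links whose sources cover $\Omega$ and whose ranges cover $\Sigma$ gives an atlas.

\subsection{The countably generated case}

\begin{lemma}\label{L.local}
In the setting of Assumption~\ref{A}, suppose that $A$ is generated by $D$ and a countable set. Let $b\in M$ be a contraction with $k_b(\omega,s)>0$, and let $0<\eps\le1$. There are $p\ni\omega$ and $q\ni s$ such that for every contraction $z\in C$, some $d\in D$ satisfies
\begin{equation}\label{E.local}
\|zqbp-qbpd\|\le\eps.
\end{equation}
\end{lemma}

\begin{proof}
For $a\in L1_D$, (D2) and \eqref{E.strong} give
\[
\lim_{q\ni s}\lim_{p\ni\omega}\|qap\|^2=\lim_{q\ni s}\varphi_\omega(a^*qa)=|\ip{a\delta_\omega}{\zeta_s}|^2.
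\]
Put $\lambda(a)=\ip{a\delta_\omega}{\zeta_s}/\ip{b\delta_\omega}{\zeta_s}$ and apply this to $a-\lambda(a)b$. Since the norms decrease with $p$ and $q$, we get
\begin{equation}\label{E.excise}
\lim_{p\ni\omega,\ q\ni s}\|qap-\lambda(a)qbp\|=0.
\end{equation}

By (D1), there is a countable set of normalizers $v_1=1_D,v_2,\dots$, closed under products and adjoints, which together with $D$ generates $A$. The sets $A_n=v_1D+\dots+v_nD$ form a filtration. Let $n$ be given by Lemma~\ref{L.corner} for the error $\eps/2m$.

Among $v_1,\dots,v_n$, choose one representative for each value of $\alpha_{v_i}(\omega)$ which is defined, and multiply the representatives on the right by a small $p_0\ni\omega$. By Lemma~\ref{L.free}, this gives normalizers $w_1,\dots,w_l$ with source $p_0$ and orthogonal ranges such that $A_np_0\subseteq\sum_jw_jD$. For $a\in A_n$ we then have $ap_0=\sum_jw_jd_j$, where $d_j=w_j^*ap_0\in D$ has norm at most $\|a\|$.

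Let $z\in C$ be a contraction. Since $zb=\sum_ic_i(c_i^*zb)$, there are $d_{ij}\in D$ with $\|d_{ij}\|\le2$ and
\[
\Big\|zbp_0-\sum_{i,j}c_iw_jd_{ij}\Big\|\le\eps/2.
\]
By \eqref{E.excise}, we can choose neighbourhoods $p\le p_0$ of $\omega$ and $q$ of $s$, independently of $z$, such that $\|qc_iw_jp-\lambda(c_iw_j)qbp\|\le\eps/(4ml)$ for all $i,j$. Then $d=\sum_{i,j}\lambda(c_iw_j)d_{ij}$ is as required.
\end{proof}

We turn this approximate intertwining into an exact one by averaging, as is done for Cartan subalgebras of von Neumann algebras in \cite[Appendix]{Popa}. Here the averages have to converge in norm.

\begin{theorem}\label{T.links}
In the setting of Assumption~\ref{A}, suppose that $A$ is generated by $D$ and a countable set. Then there are finitely many links whose sources cover $\Omega$ and whose ranges cover $\Sigma$.
\end{theorem}

\begin{proof}
Let $\omega_0$ and $s_0$ be related. By compactness, it suffices to find a link whose source contains $\omega_0$ and whose range contains $s_0$. Choose a contraction $b\in M$ such that $k=k_b$ satisfies $k(\omega_0,s_0)=16\gamma>0$. Take $p$ and $q$ from Lemma~\ref{L.local} with $\eps^2=\gamma/2$. Shrinking $p$ preserves \eqref{E.local}, so by (D2) we may assume that
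\begin{equation}\label{E.below}
pb^*qbp\ge8\gamma p.
\end{equation}

Let $\omega\in p$ and $e\le q$. Applying the operator in \eqref{E.local}, with $z=e$, to $\delta_\omega$ gives
\[
|1-d(\omega)|^2k(\omega,e)+|d(\omega)|^2k(\omega,q-e)\le\gamma/2.
\]
The two coefficients sum to at least $1/2$. So one of $k(\omega,e)$ and $k(\omega,q-e)$ is at most $\gamma$, and by \eqref{E.below} the other is at least $7\gamma$. Since $2\gamma<7\gamma$, the sets $e\le q$ with $k(\omega,e)\le\gamma$ are closed under finite unions. They thus form a maximal ideal of clopen subsets of $q$. Consequently there is a point $f(\omega)\in q$ such that
\begin{equation}\label{E.f}
k(\omega,q\setminus\{f(\omega)\})\le\gamma\quad\text{and}\quad k(\omega,f(\omega))\ge7\gamma.
\end{equation}
In particular, $f(\omega_0)=s_0$. For $e\le q$, the set $f^{-1}(e)=\{\omega\in p\mid k(\omega,e)>\gamma\}$ is open by \eqref{E.cont}, so $f$ is continuous.

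The map $f$ is also injective. Suppose that $f(\omega)=f(\omega')=s$ with $\omega\ne\omega'$. Some unit vector $\xi$ in the span of $\delta_\omega$ and $\delta_{\omega'}$ has $b\xi\perp\zeta_s$. Then \eqref{E.f} gives $\|qb\xi\|^2\le2\gamma$, contradicting \eqref{E.below}. Hence $\theta(z)=z\circ f$ defines a $^*$-homomorphism from $C$ onto $Dp$.

\begin{claim}\label{C.offdiag}
For every $\eps>0$, each $s\in q$ has a neighbourhood $e\le q$ such that $\|e_1b\theta(e_2)\|\le\eps$ for all orthogonal $e_1,e_2\le e$.
\end{claim}

\begin{proof}
If $s\notin f(p)$, take $e$ disjoint from the compact set $f(p)$. Otherwise $s=f(\omega)$ for some $\omega\in p$. Let $p'\ni\omega$ and $q'\ni s$ be given by Lemma~\ref{L.local} for an error $\eps'$. As $f$ is injective, there is a neighbourhood $e\le qq'$ of $s$ disjoint from $f(p\setminus p')$. Thus $\theta(e)\le p'$. For orthogonal $e_1,e_2\le e$, there is then $d\in D$ with
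\[
\|e_1b\theta(e_2)-q'b\theta(e_2)d\|\le\eps'.
\]
For $\omega'\in\theta(e_2)$, apply this operator to $\delta_{\omega'}$ and pair the result with $\zeta_{f(\omega')}$. Since $f(\omega')\in e_2$, the first term vanishes, and \eqref{E.f} gives $|d(\omega')|\le\eps'(7\gamma)^{-1/2}$. Therefore $\|e_1b\theta(e_2)\|\le\eps'(1+(7\gamma)^{-1/2})$. This is at most $\eps$ if $\eps'$ is small enough.
\end{proof}

For a finite clopen partition $P$ of $q$, put $w_P=\sum_{e\in P}eb\theta(e)$. Given $\eps>0$, compactness provides a partition $P$ whose pieces all satisfy the estimate of Claim~\ref{C.offdiag}. Let $Q$ refine $P$, and let $e\in P$. Then
\[
e(w_P-w_Q)\theta(e)=\sum_{\substack{e',e''\in Q,\ e'\ne e''\\ e',e''\le e}}e'b\theta(e'')=4\,\mathbb E\big[e_1b\theta(e-e_1)\big],
\]
where $e_1$ is the union of a uniformly random set of pieces of $Q$ below $e$. These blocks have orthogonal sources and orthogonal ranges, and they sum to $w_P-w_Q$. Hence $\|w_P-w_Q\|\le4\eps$.

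The net $(w_P)$ therefore converges in norm to some $w=wp\in M$. If $z\in C$ is a projection, then $zw_P=w_P\theta(z)$ for all sufficiently fine $P$. So $zw=w\theta(z)$ for all $z\in C$. It follows that $w^*w$ commutes with $\theta(C)=Dp$, hence with $D$, and so $w^*w\in D$. By \eqref{E.strong}, its value at $\omega\in p$ is
\[
\|w\delta_\omega\|^2=k(\omega,f(\omega))\ge7\gamma.
\]
Let $u=w(w^*w)^{-1/2}$, with the inverse taken in $Dp$. Then $u^*u=p$ and $zu=u\theta(z)$ for $z\in C$. So $uu^*$ commutes with $C$ and belongs to $C$. The identities $u^*zu=\theta(z)$ and $u\theta(z)u^*=zuu^*$ show that $u$ is a link with $f_u=f$.
\end{proof}

\subsection{The Stonean case}
Without countable generation, we use the following colouring lemma. It is an analogue for kernels of Frol\'ik's theorem on fixed points in Stonean spaces (\cite{Fro}).

\begin{lemma}\label{L.colour}
Let $\Sigma$ be Stonean and let $K\colon\Sigma\times\Sigma\to[0,1]$ be symmetric. Suppose that
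\begin{enumerate}[label=\textup{(\roman*)}]
\item $K(s,\Sigma)\le1$ for all $s$, and $K(\cdot,q)$ is continuous for all clopen $q$;
\item for every $\eps>0$ there is $\tau(\eps)>0$ such that, whenever $s\in\Sigma$ and $S\subseteq\Sigma$ satisfy $K(s,S)\ge\eps$, some $t\in S$ has $K(s,t)>\tau(\eps)$.
\end{enumerate}
Then for every $\eta>0$ there is a finite clopen partition of $\Sigma$ such that $K(s,t)<\eta$ for all distinct $s$ and $t$ in the same piece.
\end{lemma}

\begin{proof}
By (i), the following is impossible for any fixed $\gamma>0$:
\begin{itemize}
\item[$(*)$] there are decreasing nonempty clopen sets $q_n$ and pairwise disjoint clopen sets $e_n$, for $n\ge1$, with $K(\cdot,e_n)>\gamma$ on $q_n$.
\end{itemize}
Call a set \emph{$\eps$-independent} if $K(s,t)\le\eps$ for all distinct $s,t$ in it.

\emph{Step 1. For $\eps>0$, every nonempty clopen $q_0$ contains a nonempty $\eps$-independent clopen set.} Suppose not. Given $q_{n-1}\subseteq q_0$, choose distinct $s,t\in q_{n-1}$ with $K(s,t)>\eps$. Choose a clopen $e_n$ with $t\in e_n\subseteq q_{n-1}\setminus\{s\}$. Then choose a clopen neighbourhood $q_n\subseteq q_{n-1}\setminus e_n$ of $s$ on which $K(\cdot,e_n)>\eps$. This recursion produces $(*)$.

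\emph{Step 2. If $N$ is closed and nowhere dense and $\eps>0$, then every nonempty clopen $q_0$ contains a point $s$ with $K(s,N)<\eps$.} Suppose not, and put $\gamma=\tau(\tau(\eps))$. Assume that we have chosen $q_{n-1}\subseteq q_0$ and clopen sets $e_1,\dots,e_{n-1}$ disjoint from $N$. By (ii) and symmetry, the open set
\[
\{t\mid K(t,q_{n-1})>\tau(\eps)\}\setminus(e_1\cup\dots\cup e_{n-1})
\]
meets $N$. Being open and nonempty, it also contains a point $t\notin N$. By (ii), $K(s,t)>\gamma$ for some $s\in q_{n-1}$. Choose a clopen $e_n\ni t$ disjoint from $N$ and from the earlier $e_i$. Then choose a clopen neighbourhood $q_n\subseteq q_{n-1}$ of $s$ on which $K(\cdot,e_n)>\gamma$. Again we obtain $(*)$.

\emph{Step 3.} Put $\eps=\tau(\eta/4)$ and fix an integer $l>1/\eps$. By Zorn's lemma, there is a maximal tuple $(U_1,\dots,U_l)$ of pairwise disjoint open $\eps$-independent sets. Their closures $Q_i$ are clopen and pairwise disjoint.

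Suppose that some $s$ lies outside all the $Q_i$. Then $K(s,Q_i)<\eps$ for some $i$, and this inequality persists on a neighbourhood of $s$ disjoint from all the $Q_j$. Step~1 gives a nonempty open subset of this neighbourhood which can be added to $U_i$, contradicting maximality. So the $Q_i$ partition $\Sigma$.

Finally, suppose that distinct $s,t\in Q_i$ satisfy $K(s,t)\ge\eta$. Choose disjoint clopen sets $q\ni s$ and $e\ni t$ inside $Q_i$ with $K(\cdot,e)>\eta/2$ on $q$. Step~2, with $N=Q_i\setminus U_i$, gives $s'\in q\cap U_i$ with $K(s',N)<\eta/4$. Then $K(s',e\cap U_i)>\eta/4$. By (ii), $K(s',t')>\eps$ for some $t'\in e\cap U_i$. This contradicts the independence of $U_i$.
\end{proof}

\begin{lemma}\label{L.single}
In the setting of Assumption~\ref{A}, suppose that $\Omega$ and $\Sigma$ are Stonean. Let $b\in M$ be a contraction and let $\eps>0$.
\begin{enumerate}
\item Each point of $\Sigma$ has a neighbourhood $q$ such that, for every $\omega\in\Omega$, the family $(k_b(\omega,s))_{s\in q}$ has sum at most $\eps$ after one largest term is removed.
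\item Each point of $\Omega$ has a neighbourhood $p$ such that, for every $s\in\Sigma$, the family $(k_b(\omega,s))_{\omega\in p}$ has the same property.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, it suffices to prove (1). Write $k=k_b$ and
\[
K(s,t)=\sum_{\omega\in\Omega}k(\omega,s)k(\omega,t).
\]
This kernel is symmetric and has row sums at most $1$. For clopen $q$, the function $d=k(\cdot,q)$ belongs to $D$ by \eqref{E.cont}. Since $b^*\zeta_s\in\ell_2(\Omega)$, we have $K(s,q)=\ip{bdb^*\zeta_s}{\zeta_s}$, which is continuous in $s$.

To check (ii) of Lemma~\ref{L.colour} for a given $\eps'$, choose $\eta'$ as in Proposition~\ref{P.tight} for both $b$ and $b^*$, with error $\eps'/4$. In the double sum defining $K(s,S)$, the terms with a factor smaller than $\eta'$ contribute at most $\eps'/2$. So $K(s,S)\ge\eps'$ implies that $K(s,t)\ge(\eta')^2$ for some $t\in S$.

Now let $\eta$ be given by Proposition~\ref{P.tight} for $b$ and $\eps$. Let $q$ be a piece of the partition given by Lemma~\ref{L.colour} for $\eta^2$. For each $\omega$, at most one $s\in q$ has $k(\omega,s)\ge\eta$. The terms smaller than $\eta$ sum to at most $\eps$.
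\end{proof}

\begin{theorem}\label{T.stonean}
In the setting of Assumption~\ref{A}, if $\Omega$ and $\Sigma$ are Stonean, then there is an atlas.
\end{theorem}

\begin{proof}
Call a homeomorphism $f$ from a clopen subset of $\Omega$ onto a clopen subset of $\Sigma$ a \emph{chart} if $\inf_{\omega\in\dom f}k_b(\omega,f(\omega))>0$ for some contraction $b\in M$.

We first find a chart through any related pair $(\omega_0,s_0)$. Choose a contraction $b$ such that $k=k_b$ satisfies $k(\omega_0,s_0)=4\eps>0$. Take $p\ni\omega_0$ and $q\ni s_0$ from Lemma~\ref{L.single}, and shrink $p$ so that $k(\cdot,q)>3\eps$ on $p$. Every row and every column of the restriction of $k$ to $p\times q$ has at most one entry larger than $\eps$. For $\omega\in p$, there is $f(\omega)\in q$ with
\[
k(\omega,f(\omega))>2\eps\quad\text{and}\quad k(\omega,q\setminus\{f(\omega)\})\le\eps.
\]
Thus $f$ is injective and $f(\omega_0)=s_0$. For clopen $e\le q$ and $p'\le p$, we have
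\[
f^{-1}(e)=\{\omega\in p\mid k(\omega,e)>\eps\},\qquad f(p')=\{s\in q\mid k(p',s)>2\eps\}.
\]
For the second equality, note that $k(p',s)>2\eps$ forces $k(\omega,s)>\eps$ for some $\omega\in p'$. Both sets are open, by \eqref{E.cont} and its symmetric version. So $f$ is a chart.

By compactness, finitely many charts have domains covering $\Omega$ and ranges covering $\Sigma$. We show that they form an atlas. If $f$ is a chart witnessed by $b$ and $v$ is a normalizer of $D$, then $f\alpha_v$ is a chart witnessed by $bv$. By this and symmetry, it suffices to prove that $f'f^{-1}\in\ps C$ for charts $f$ and $f'$ with the same domain.

Let $b$ and $b'$ witness that $f$ and $f'$ are charts, with a common lower bound $\gamma\in(0,1]$. Let $p\subseteq\dom f$ be as in Lemma~\ref{L.single}(2) for $b$ and $\eps=\gamma^2/4$. For $\omega\in p$, the entry $k_b(\omega,f(\omega))$ exceeds $\eps$, so it is the largest one in its column over $p$. Hence
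\[
\|pb^*\zeta_{f(\omega)}-\ip{b^*\zeta_{f(\omega)}}{\delta_\omega}\delta_\omega\|\le\gamma/2.
\]
It follows that $b'pb^*\in B$ satisfies
\[
|\ip{b'pb^*\zeta_{f(\omega)}}{\zeta_{f'(\omega)}}|\ge\gamma-\gamma/2\qquad(\omega\in p).
\]
By Lemma~\ref{L.detect}, the restriction of $f'f^{-1}$ to $f(p)$ belongs to $\ps C$. Such sets $p$ cover $\dom f$, so $f'f^{-1}\in\ps C$.
\end{proof}

\section{Obtaining rigidity}\label{S.rigidity}

\subsection{The case of Morita equivalence}

\begin{proof}[Proof of Theorem~\ref{T.groupoid}]
By \S\ref{S.examples}(2), the linking algebra satisfies Assumption~\ref{A}, with $G(D)\cong G$ and $G(C)\cong G'$. Theorem~\ref{T.stonean} or Theorem~\ref{T.links} provides an atlas, and Lemma~\ref{L.atlas} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Morita}]
The algebras are unital, so (2) and (3) are equivalent by \cite[Theorem~1.2]{BGR}. If $f\colon X\to Y$ is a coarse equivalence, choose $X_0\subseteq X$ which $f$ maps bijectively onto $f(X)$. Then $\cstu(X_0)\cong\cstu(f(X))$ is a full corner of both algebras. So (1) implies (2).

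Assume (2). The spaces $\Omega=\beta X$ and $\Sigma=\beta Y$ are Stonean, so Theorem~\ref{T.stonean} provides an atlas. Its members and their inverses preserve isolated points. The maps $F$ and $F'$ in the proof of Lemma~\ref{L.atlas} therefore restrict to maps between $X$ and $Y$. By \S\ref{S.examples}(1), $\cE_D$ and $\cE_C$ restrict to the given coarse structures on $X$ and $Y$. This proves (1).
\end{proof}

\subsection{The case of isomorphism}
To assemble links into a unitary, we have to rearrange their ranges into a partition. Hall's marriage theorem has been used for such purposes since \cite{WW}. The passage from a Murray--von Neumann equivalence to a matching appears, for $J=0$, in \cite[\S7]{Zha}.

\begin{lemma}\label{L.match}
Let $Y$ be a u.l.f.\ coarse space, let $J$ be a geometric ideal, and let $\pi\colon\cstu(Y)\to\cstu(Y)/J$ be the quotient map. Let $u_1,\dots,u_n$ be partial isometries in the quotient such that $\sum_iu_i^*u_i=1$ and each $u_iu_i^*$ lies in the canonical masa. Then there are partial translations $g_i$ such that the elements $t_i=\pi(v_{g_i})$ satisfy $t_i^*t_i=u_iu_i^*$ and $\sum_it_it_i^*=1$.
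\end{lemma}

\begin{proof}
Choose $S_i\subseteq Y$ with $\pi(\chi_{S_i})=u_iu_i^*$, and put $S=\bigsqcup_iS_i\times\{i\}$. Note that $u_iu_j^*=0$ for $i\ne j$. Choose controlled operators $a_i=\chi_{S_i}a_i$ with $\pi(a_i)$ so close to $u_i$ that the column $a=(a_i)\colon\ell_2(Y)\to\ell_2(S)$ satisfies
\[
\|\pi(a^*a-1)\|<1\quad\text{and}\quad\|\pi(aa^*-\chi_S)\|<1.
\]
Here $\pi$ is applied entrywise to matrices. Using the approximate unit from \S\ref{S.roe}, choose $N\subseteq Y$ with $\chi_N\in J$ such that the sets $Y_0=Y\setminus N$ and $S_0=S\setminus(N\times\{1,\dots,n\})$ satisfy
\[
\|(a^*a-1)\chi_{Y_0}\|<1\quad\text{and}\quad\|(aa^*-\chi_S)\chi_{S_0}\|<1.
\]
Then $a$ is injective on $\ell_2(Y_0)$ and $a^*$ is injective on $\ell_2(S_0)$.

The nonzero entries of $a$ define a locally finite bipartite graph on $Y\sqcup S$. By counting dimensions, every finite subset of $Y_0$ or of $S_0$ has at least as many neighbours as elements. Hall's theorem gives injections $Y_0\to S$ and $S_0\to Y$ along edges. Their union is an injective partial map $h$ on $Y\sqcup S$, whose orbits are even cycles and finite or infinite paths. Each orbit splits into pairs $\{z,h(z)\}$, leaving over at most the last point of a finite path. Such a point is not in $\dom h$. We thus obtain a matching which covers $Y_0\sqcup S_0$. Let $g_i(y)$ be the partner of $(y,i)$, whenever there is one. These maps are as required, since $\chi_N\in J$.
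\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
We may assume that the quotients are nonzero and, by symmetry, that $J$ is geometric. Let $L=\cstu(Y)/J$, let $C$ be its canonical masa, and let $D$ be the image under $\Phi$ of the other canonical masa. Then Assumption~\ref{A} holds with $1_D=1_C=1$.

We claim that there are finitely many links whose sources cover $\Omega$. In case (b) this is Theorem~\ref{T.links}, whose conclusion is symmetric in $D$ and $C$.

In case (a), $\Phi=\Ad U$ for a unitary $U\colon\ell_2(X)\to\ell_2(Y)$; see \cite[Lemma~3.1]{SW}, and \cite[Proposition~3.2]{Zha} for general coarse spaces. The representation on $\ell_2(Y)$ is a sum of inequivalent irreducible representations, one for each coarse component, so we regard it as a summand of $H$. We may take $(\zeta_y)_{y\in Y}$ to be its standard basis, and $(\delta_x)_{x\in X}$ to be the image under $U$ of the standard basis of $\ell_2(X)$. The vectors $\zeta_s$ with $s\notin Y$ are orthogonal to $\ell_2(Y)$. So Proposition~\ref{P.tight}, with $b=1$, gives $\eta>0$ and $h\colon X\to Y$ such that $|\ip{\delta_x}{\zeta_{h(x)}}|^2\ge\eta$ for all $x$. The fibres of $h$ have at most $1/\eta$ points. Hence $X$ is a finite union of sets on which $h$ is injective.

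Let $X'$ be one of these sets. Define a partial isometry $W$ on $\ell_2(Y)$ by $W\delta_x=\zeta_{h(x)}$ for $x\in X'$, and $W\delta_x=0$ otherwise. For $S\subseteq X'$ write $p_S=\Phi(\chi_S)$, so that $Wp_SW^*=\chi_{h(S)}$. For every finite partition $X'=\bigsqcup_iS_i$,
\[
W\sum_ip_{S_i}W^*p_{S_i}=\sum_i\chi_{h(S_i)}p_{S_i}\in L.
\]
By Theorem~\ref{T.paving}, $Wd\in L$, where $d\in Dp_{X'}$ is given by $d(x)=\ip{\delta_x}{\zeta_{h(x)}}$. Since $d$ is invertible in $Dp_{X'}$, we have $W\in L$. Thus $W$ is a link with source $p_{X'}$, and the claim follows.

In either case, cut down the links to obtain links $u_1,\dots,u_n$ whose sources partition $\Omega$. Let $t_i$ be given by Lemma~\ref{L.match}. Then $u=\sum_it_iu_i$ is a unitary, and for $d\in D$,
\[
udu^*=\sum_it_iu_idu_i^*t_i^*\in C.
\]
As $D$ is maximal abelian, $uDu^*=C$.

In case (a), $uU$ conjugates $\ell_\infty(X)$ onto $\ell_\infty(Y)$. So $uU=zv_f$ for a bijection $f$ and a unitary $z\in\ell_\infty(Y)$, and $\Phi=\Ad(u^*zv_f)$. For each partial translation $g$ of $X$, we get $v_{fgf^{-1}}\in\cstu(Y)$. The graph of $fgf^{-1}$ lies in the support of any controlled operator at distance less than $1$ from $v_{fgf^{-1}}$, so it is an entourage. Hence $f$ is coarse, and so is $f^{-1}$ by symmetry.

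Finally, let $X=Y$. As $\ell_\infty(X)$ is its own commutant, $\Ad v_f$ is inner if and only if $v_f\in\cstu(X)$. This holds if and only if $f$ is close to the identity, which gives the description of $\mathrm{Out}(\cstu(X))$.
\end{proof}

\section{Coronas, groups and ghosts}\label{S.appl}

\begin{proof}[Proof of Theorem~\ref{T.corona}]
By Theorem~\ref{T.main}(b), we may assume that a given isomorphism maps $\ell_\infty(X)/c_0(X)$ onto $\ell_\infty(Y)/c_0(Y)$. It then preserves normalizers, and (1) follows from \S\ref{S.examples}(1).

Under the hypothesis of (2), the resulting isomorphism $\cP(X)/\Fin\to\cP(Y)/\Fin$ is induced by a bijection $f\colon X'\to Y'$ between cofinite sets. Let $g$ be a partial translation of $X'$. Then $fgf^{-1}$ induces the same partial homeomorphism of $\beta Y\setminus Y$ as some partial translation $g'$ of $Y$. The two maps agree outside a finite set, since otherwise some infinite set would have disjoint images under them. Finite subsets of $Y\times Y$ are entourages, so $fgf^{-1}$ is a partial translation. Hence $f$ is coarse, and so is $f^{-1}$ by symmetry. The converse holds because deleting finitely many points does not change the corona.
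\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.group}]
Let $D$ and $C$ be the canonical masas of $A$ and $B$. Their spectra are nonempty closed invariant sets $\Omega\subseteq\beta\Gamma$ and $\Sigma\subseteq\beta\Lambda$. For $g\ne1$, the group $\Gamma$ splits into three sets each disjoint from its translate by $g$. So $\Gamma$ acts freely on $\beta\Gamma$. By Lemma~\ref{L.detect}, $\cE_D$ is generated by the graphs of the translations of $\Omega$. Thus each orbit map $g\mapsto g\omega$ is a bijective coarse equivalence from $\Gamma$ onto a coarse component of $(\Omega,\cE_D)$. The same holds for $\Lambda$. It therefore suffices to find a coarse equivalence $(\Omega,\cE_D)\to(\Sigma,\cE_C)$, bijective in case (2).

(1) Replacing the linking algebra by a simple quotient, we may assume that $A$ and $B$ are simple. Then $\Omega$ is minimal, since a nonempty proper closed invariant set $\Omega_0$ would give a nonzero nonfaithful representation of $A$ on $\ell_2(\Omega_0)$. A minimal subset of $\beta\Gamma$ is a retract of $\beta\Gamma$: it is a minimal left ideal of this semigroup, and right multiplication by one of its idempotents is a retraction (\cite{Ell}). Retracts of Stonean spaces are Stonean. So $\Omega$, and likewise $\Sigma$, is Stonean. Theorem~\ref{T.stonean} and Lemma~\ref{L.atlas} now apply.

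(2) Take $L=A=B$. By Theorem~\ref{T.links} and Lemma~\ref{L.atlas}, there are links $u_i$ whose sources partition $\Omega$ and such that $F=\bigcup_if_{u_i}$ is a coarse equivalence. The $u_i$ act on $\ell_2(\Sigma)$ as elements of $\cstu(\Sigma,\cE_C)$. Apply Lemma~\ref{L.match} to the coarse space $(\Sigma,\cE_C)$ and the zero ideal. We obtain partial translations $g_i$ with domains $\ran f_{u_i}$ whose ranges partition $\Sigma$. Then $\bigcup_ig_if_{u_i}$ is a bijection close to $F$, hence a bijective coarse equivalence.
\end{proof}

\subsection{Nongeometric ideals}
For metric spaces and arbitrary ideals, Theorem~\ref{T.links} still conjugates the two masas piece by piece. We end by showing that the pieces cannot always be assembled. For a u.l.f.\ metric space $X$, let $I_X$ be the ideal of \emph{ghosts} in $\cstu(X)$, that is, of operators whose matrices belong to $c_0(X\times X)$. The example uses the usual ghost projections of expanders, which also underlie Zhang's counterexample to embedding rigidity (\cite{Zha2}).

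\begin{proposition}\label{P.ghost}
There are u.l.f.\ metric spaces $X$ and $Y$ such that $\cstu(X)/I_X$ and $\cstu(Y)/I_Y$ are isomorphic, but no isomorphism between them maps the canonical masa onto the canonical masa.
\end{proposition}

\begin{proof}
Fix connected graphs on the sets $\{0,1\}^j$, for $j\ge0$, with uniformly bounded degrees and with the nonzero eigenvalues of their Laplacians uniformly bounded away from $0$ (see \cite{HLW}). Let $X_n=\bigsqcup_{j\le n}\{0,1\}^j$ be the binary tree of depth $n$, with these graphs added on its levels. Let $X$ be the coarse disjoint union of the $X_n$, and let $Y\subseteq X$ be the complement of the set of roots.

Let $\xi_{n,j}$ be the normalized constant function on level $j$ of $X_n$. The projection $P$ onto the closed span of these vectors is the kernel projection of the direct sum of the level Laplacians. By the spectral gap, $P\in\cstu(X)$. Define a controlled operator $V$ by $V\delta_x=(\delta_{x0}+\delta_{x1})/\sqrt2$ if $x$ is not a leaf, and $V\delta_x=0$ otherwise.

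The partial isometry $u=VP+1-P$ is the identity on $\ker P$, sends $\xi_{n,j}$ to $\xi_{n,j+1}$ for $j<n$, and annihilates $\xi_{n,n}$. Thus $uu^*=\chi_Y$. The operator $1-u^*u$ is the projection onto the closed span of the $\xi_{n,n}$, which is a ghost. Since $\chi_Y\cstu(X)\chi_Y=\cstu(Y)$, conjugation by $u$ induces an isomorphism $\cstu(X)/I_X\to\cstu(Y)/I_Y$.

The partial translation $x0\mapsto x1$ of $Y$ gives a normalizer $v$ with $v^*v+vv^*=1$. Suppose that the canonical masa $\ell_\infty(X)/c_0(X)$ of $\cstu(X)/I_X$ had such a normalizer. By \S\ref{S.examples}(1), the domain and range of some partial translation of $X$ would partition $X$ modulo a finite set. For large $n$, this would split $X_n$ into pairs. But $|X_n|=2^{n+1}-1$ is odd.
\end{proof}

\end{document}
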